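\documentclass[12pt]{article}

\usepackage{a4wide}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\setlist[enumerate]{label={\rm(\roman*)}}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\Co}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\hh}{\mathfrak h}
\newcommand{\mm}{\mathfrak m}
\newcommand{\F}{\mathcal F}
\newcommand{\V}{\mathcal V}
\newcommand{\tr}{\mathrm{Tr}}
\newcommand{\Per}{\mathrm{Per}}
\newcommand{\const}{\mathrm{const}}
\newcommand{\Nex}{N_{\mathrm{ex}}}
\newcommand{\di}{\mathrm d}
\newcommand{\eu}{\mathrm e}
\newcommand{\iu}{\mathrm i}
\newcommand{\jb}[1]{\langle #1\rangle}
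\newcommand{\kb}[2]{|#1\rangle\langle #2|}

\title{Quantum Hall ferromagnetism and the odd integer\\ Hall effect for a weakly interacting magnetic Fermi gas\\ with Landau level mixing}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study a two-dimensional continuum gas of spin-$1/2$ fermions in a constant magnetic field, with no Zeeman term and with a weak, smooth, short-range pair potential of positive type. At odd integer filling the free gas has an exponentially degenerate ground state and no charge gap. We prove that the interaction opens a charge gap of the order of the coupling constant, and that the ground states form a single multiplet with the spin of one fully polarized Landau level. The result concerns the many-body Schr\"odinger operator itself: there is no Hartree--Fock approximation, no projection onto a Landau level and no ultraviolet cutoff. It is uniform in the volume, allows a weak external potential, and extends to fermions with $\kappa$ components at every integer filling not divisible by $\kappa$.

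As a consequence, the Hall conductivity at such a filling $\nu$ equals $\nu/2\pi$, both in the sense of St\v reda and as a Chern number. These quantum Hall phases are created by the interaction and are absent from the free gas.
\end{abstract}

\tableofcontents

\section{Introduction and main results}

This paper is about the integer quantum Hall states which owe their existence to the interaction. Our starting point is the work of Cornean, Giacomelli, Monaco and Thorn \cite{CGMT}. They prove quantization of the Hall conductivity for a spinless continuum gas in the Hartree--Fock approximation, when the chemical potential lies in a gap of the Landau operator. We restore the spin, remove the approximation, and treat the fillings at which no such gap is available. Apart from a few classical facts, which are stated where they are used, the proofs are self-contained.

\paragraph{Fermi gases with spin in a magnetic field.}
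Let $b>0$ and set
\[
A(x)=\tfrac12(-x_2,x_1),\qquad \phi(x,y)=\tfrac12(x_2y_1-x_1y_2),\qquad (\tau_y\psi)(x)=\eu^{\iu b\phi(x,y)}\psi(x-y).
\]
We work on the torus $\T=\R^2/L\Z^2$, where $bL^2=2\pi M$ with $M$ a positive integer. Given $\theta\in(\R/2\pi\Z)^2$, the orbital space $\hh$ consists of the locally square integrable functions with $\tau_{(L,0)}\psi=\eu^{\iu\theta_1}\psi$ and $\tau_{(0,L)}\psi=\eu^{\iu\theta_2}\psi$, and carries the norm of $L^2(\T)$. On $\hh$, the operator $(-\iu\nabla-bA)^2$ has the eigenvalues $(2j+1)b$, $j\ge0$, with spectral projections $P_j$ of rank $M$.

Each particle has $\kappa\geq2$ internal states; electron spin corresponds to $\kappa=2$. On $\bigwedge^N(\hh\otimes\Co^\kappa)$ we consider
\begin{equation}\label{eq:H}
H_N=\sum_{i=1}^N\Big(\big(-\iu\nabla_{x_i}-bA(x_i)\big)^2+u(x_i)\Big)+\lambda\sum_{1\le i<j\le N}v_L(x_i-x_j),
\end{equation}
where $u\in C^3(\T)$ is real and $v_L(x)=\sum_{z\in L\Z^2}v(x+z)$. We write $E_N$ for the lowest eigenvalue of $H_N$, and $H=\bigoplus_NH_N$ for the Hamiltonian on the Fock space $\F$. It commutes with the action of $SU(\kappa)$ on the internal states. With $\hat v(q)=\int\eu^{-\iu q\cdot x}v(x)\,\di x$, we assume that
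\begin{equation}\label{eq:v}
v\text{ is a real, even Schwartz function},\qquad \hat v\geq0,\qquad \hat v(0)>0 .
\end{equation}
An example is the softened, screened Coulomb potential $\eu^{-\alpha\sqrt{|x|^2+d^2}}/\sqrt{|x|^2+d^2}$, $\alpha,d>0$.

We are interested in $N=\nu M$ particles, where the filling is an integer of the form
\begin{equation}\label{eq:nu}
\nu=\kappa n+m,\qquad n\geq0,\quad 1\leq m\leq\kappa-1 .
\end{equation}
For electrons these are the odd integers. When $\lambda=0$ and $u=0$, the $n$-th Landau level is only partly occupied. The ground state then has degeneracy $\binom{\kappa M}{mM}$, and the \emph{charge gap}
\[
\Delta=E_{\nu M+1}+E_{\nu M-1}-2E_{\nu M}
\]
is zero.

\paragraph{Hartree--Fock theory and the projected model.}
Let $\Phi$ be the Slater determinant in which the levels $j<n$ are completely filled and the level $n$ is filled in the first $m$ internal states. Let $\V$ be the span of its $SU(\kappa)$ orbit. Hartree--Fock theory predicts that exchange selects these polarized states and splits the Landau level \cite{AU}. The resulting \emph{quantum Hall ferromagnet} is the accepted explanation of the odd Hall plateaus at small Zeeman energy. Its spin waves were computed in \cite{BIE,KH}. Its charged excitations can be extended spin textures, the skyrmions of \cite{SKKR}, so a lower bound on $\Delta$ must allow for arbitrarily many reversed spins.

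If the interaction is projected onto the $n$-th level, it becomes a sum of squares which vanishes on $\V$. This is a form of the flat-band ferromagnetism of Mielke and Tasaki \cite{Mielke,Tasaki92}; see \cite{KMTT} for topological bands. For the analogous projected model of twisted bilayer graphene, Stubbs, Ragone, MacDonald and Lin \cite{SRML} determine all the ground states at fixed volume, and they list the excitation gaps as an open question.

\paragraph{Landau level mixing.}
The projection neglects an energy of order $\lambda^2M$, while spin waves are expected to cost only $\lambda/M$. At fixed $\lambda$ it therefore does not identify the ground states of a large system. The stability theorems for gapped lattice fermions \cite{GMP,Hastings,DS} cannot be used either, because there is no gap to start from. In the continuum one also lacks the usual Lieb--Robinson bounds for \eqref{eq:H}; see \cite{BD,LLS} for what is known. The closest rigorous results of which we are aware are due to Tasaki. They establish ferromagnetism in specially constructed Hubbard models with nearly flat bands \cite{Tasaki03}, and stability against one spin flip for more general hopping \cite{Tasaki96}. Both use a basis of localized orbitals, which a Landau level does not have.

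\subsection{Main results}

For $0\le j\le n$ let
\begin{equation}\label{eq:Fj}
F_j(q)=\frac{j!}{n!}\,t^{n-j}\,L^{(n-j)}_j(t)^2\,\eu^{-t},\qquad t=|q|^2/2,
\end{equation}
where $L^{(a)}_j$ are the Laguerre polynomials, and define
\begin{equation}\label{eq:mustar}
\mu_*(b,\lambda)=(2n+1)b+\lambda\bigg(\frac{\nu b\,\hat v(0)}{2\pi}-\frac1{8\pi^2}\int_{\R^2}\hat v(q)\Big(F_n+2\sum_{j<n}F_j\Big)\big(q/\sqrt b\big)\,\di q\bigg).
\end{equation}

\begin{theorem}\label{thm1}
Fix $\kappa\ge2$, a filling $\nu$ as in \eqref{eq:nu}, a potential $v$ as in \eqref{eq:v} and a compact interval $I\subset(0,\infty)$. There are constants $\lambda_0,c,C,M_0>0$ such that the following holds for all $b\in I$, $M\geq M_0$, $\theta$, $0<\lambda\leq\lambda_0$ and $\|u\|_{C^3}\leq c\lambda$.
\begin{enumerate}
\item The ground states of $H_{\nu M}$ form one irreducible representation of $SU(\kappa)$, whose Young diagram has $m$ rows of length $M$. For $\kappa=2$ this is a single multiplet of total spin $M/2$.
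\item For every $N\geq0$,
\begin{equation}\label{eq:cusp}
E_N-E_{\nu M}\geq\mu_*(b,\lambda)\,(N-\nu M)+c\lambda\,|N-\nu M| .
\end{equation}
\item The charge gap satisfies $2c\lambda\leq\Delta\leq C\lambda$.
\end{enumerate}
\end{theorem}

In particular, electrons at $\nu=1$ are completely spin polarized, although nothing in \eqref{eq:H} acts on their spin.

\begin{remark}
The proof has two parts. Section~\ref{sec:proj} shows that the projected interaction $D$ controls, uniformly in the volume, all local spin-independent fluctuations within the $n$-th level. The tool is the Lie algebra of projected densities, familiar from \cite{GMacP}. Section~\ref{sec:normal} constructs an $SU(\kappa)$-invariant unitary $U$ which removes exactly the terms of $H$ that create excitations out of $\V$. Everything else is bounded relative to the cyclotron energy and to $\lambda D$. No gap above $\V$ is needed, and none is claimed.

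The construction of $U$ borrows the successive local conjugations and the use of relative bounds from \cite{DFFR,BHM}, and the energy denominators proportional to the size of a cluster from \cite{KT,DK}. As in the unitary group approach to quantum chemistry \cite{Paldus}, we expand only in spin-summed one-body operators. High Landau levels are handled with the magnetic Gabor frame of \cite{CHP,CGMT}.
\end{remark}

Our second result concerns transport. We use units in which a filled spinless Landau level has Hall conductivity $1/2\pi$ and Chern number $1$.

\begin{theorem}\label{thm2}
Let the assumptions be those of Theorem~\ref{thm1}.
\begin{enumerate}
\item On the open set of pairs $(b,\mu)$ with $b$ in the interior of $I$ and $|\mu-\mu_*(b,\lambda)|<c\lambda$, every ground state of $H-\mu N$ has the particle density
\[
\rho(b,\mu)=\frac{\nu b}{2\pi},\qquad\text{so that}\qquad 2\pi\,\frac{\partial\rho}{\partial b}=\nu .
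\]
\item As $\theta$ varies, the highest weight ground states of $H_{\nu M}$ form a line bundle with Chern number $\nu$. Hence the Kubo Hall conductance of the ground states, averaged over $\theta$, equals $\nu/2\pi$.
\end{enumerate}
\end{theorem}

Theorem~\ref{thm2} is proved in Section~\ref{sec:hall}. Part (i) is quantization in the sense of St\v reda \cite{Streda}, which is the notion used in \cite{CGMT}. For lattice systems, quantization is known under the hypothesis of a many-body gap \cite{HM,BBDF}, and for weak interactions added to a gapped free system \cite{GMP,MMMTW}. In the latter works and in \cite{CGMT}, the integer is inherited from the free gas. Here the gaps of the free gas only give multiples of $\kappa$, and the interaction supplies all the remaining positive integers.

We stress the limits of these results. Assumption \eqref{eq:v} excludes the bare Coulomb potential, and also the local singularities allowed in \cite{CGMT}. The threshold $\lambda_0$ is not explicit and depends on $\nu$. Disorder strong enough to close the charge gap is not covered.

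\section{Preliminaries: Landau levels on the torus and a magnetic Gabor frame}\label{sec:prelim}

A magnetic translation changes $\theta$ into any other value, and it only shifts $u$. We may thus take $\theta=0$. Rescaling lengths by $\sqrt b$, dividing $H$ by $2b$ and subtracting $N/2$, we may also assume that $b=1$ and that the kinetic energy is
\[
h=\tfrac12(\Pi^2-1)=\sum_{j\geq0}jP_j,\qquad \Pi=-\iu\nabla-A .
\]
This replaces $\hat v(q)$ by $\hat v(\sqrt b\,q)/2$. Our estimates use only Schwartz seminorms of $v$ and a positive lower bound on $\hat v$ near $0$, so they are uniform for $b\in I$.

From now on $M$ is large, and constants never depend on $M$, $N$, $\lambda$ or $u$. We write $\jb x=(1+|x|^2)^{1/2}$, where distances between positions are taken on $\T$. The periodization $\Per\,\psi=\sum_{l\in\Z^2}\tau_{(L,0)}^{l_1}\tau_{(0,L)}^{l_2}\psi$ maps Schwartz functions into $\hh$, and it intertwines the planar operators $h$, $P_j$ with those on the torus. The planar kernel of $P_j$ is $\eu^{\iu\phi(x,x')}$ times a Schwartz function of $x-x'$, and equals $1/2\pi$ on the diagonal.

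\subsection{Magnetic translations and coherent states}

Let $\Gamma=(2\pi/L)\Z^2=(L/M)\Z^2$. For $q\in\Gamma$ put $\tilde q=(q_2,-q_1)$ and $T_q=\tau_{\tilde q}$. These unitaries act on $\hh$, commute with $\Pi$, and satisfy
\begin{equation}\label{eq:weyl}
T_qT_k=\eu^{-\iu\phi(q,k)}T_{q+k}.
\end{equation}
The two generators commute up to a primitive $M$-th root of unity, so the $T_q$ act irreducibly on each Landau level. For $q\in L\Z^2$ they are scalars. Moreover $\eu^{\iu q\cdot x}=T_q\eu^{\iu\tilde q\cdot\Pi}$, and the matrix elements of the oscillator displacement $\eu^{\iu\tilde q\cdot\Pi}$ give the usual form factors:
\begin{equation}\label{eq:form}
P_j\eu^{\iu q\cdot x}P_j=L^{(0)}_j(|q|^2/2)\,\eu^{-|q|^2/4}\,T_qP_j,\qquad P_n\eu^{-\iu q\cdot x}P_j\eu^{\iu q\cdot x}P_n=F_j(q)P_n .
\end{equation}
Here $F_j\geq0$ is even, $\sum_{j\geq0}F_j=1$, and $F_j$ is given by \eqref{eq:Fj} for $j\leq n$.

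For $y\in\T$ we have
\begin{equation}\label{eq:R}
R_y:=\frac1M\sum_{q\in\Gamma}\eu^{-|q|^2/4}\eu^{-\iu q\cdot y}\,T_qP_n=\kb{e_y}{e_y},\qquad e_y=\Per\,\tau_ye,
\end{equation}
with a fixed normalized Schwartz function $e$. Indeed, for $n=0$ formula \eqref{eq:form} shows that $R_y=2\pi P_0\delta_yP_0$, and the general case follows by conjugating with the ladder operators, which commute with $T_q$. For large $M$ we have $1/2\leq\|e_y\|^2\leq2$. If $\Gamma_0$ denotes the set of the $M^2$ points of $\Gamma$ in $[-L/2,L/2)^2$, then
\begin{equation}\label{eq:Rprop}
\int_\T R_y\,\di y=2\pi P_n,\qquad T_kR_yT_k^*=R_{y+\tilde k},\qquad \sum_{k\in\Gamma_0}T_kR_yT_k^*=M\|e_y\|^2P_n .
\end{equation}
The last identity follows from Schur's lemma.

\subsection{A tight frame adapted to the Landau levels}

Let $\eta=L/\lfloor L\rfloor\in[1,2]$, $\Lambda=\eta\Z^2/L\Z^2$ and $\Lambda^*=(\pi/\eta)\Z^2$. Fix a real $\chi\in C_0^\infty((-1,1)^2)$ with $\sum_{l\in\Z^2}\chi(x-l)^2=1$. For $\xi=(y,p)\in\Lambda\times\Lambda^*$, let $f_\xi$ be the $L$-periodic extension of $\chi((x-y)/\eta)\eu^{\iu p\cdot(x-y)}$. Choosing a representative of each $y$, we also put
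\[
\Psi^\circ_{y,p}=(2\eta)^{-1}\tau_y\big(\chi(\cdot/\eta)\,\eu^{\iu p\cdot(\cdot)}\big),\qquad \Psi_\xi=\Per\,\Psi^\circ_{y,p}.
\]
Expanding in Fourier series on each square $y+(-\eta,\eta)^2$ shows that $\sum_\xi\kb{\Psi_\xi}{\Psi_\xi}=1$. This is the torus version of the frame in \cite{CHP,CGMT}.

Given an integer $K>n$, let $P_\infty=1-\sum_{j\leq K}P_j$. An \emph{index} is a triple $\alpha=(y_\alpha,p_\alpha,j_\alpha)$ in $\Lambda\times\Lambda^*\times\{0,\dots,K,\infty\}$. We call it \emph{high} if $j_\alpha=\infty$, and we set
\[
g_\alpha=P_{j_\alpha}\Psi_{(y_\alpha,p_\alpha)},\qquad
d_\alpha=\begin{cases}j_\alpha&\text{if }j_\alpha\leq K,\\ n+1+|p_\alpha|^2/2&\text{if }j_\alpha=\infty.\end{cases}
\]
Then $\sum_\alpha\kb{g_\alpha}{g_\alpha}=1$ and $\|g_\alpha\|\leq1$. The group $\Lambda$ acts on indices by translating $y_\alpha$.

\begin{lemma}\label{lem:frame}
For every $s\geq0$ there is a $K>n$ such that the following holds for all $l\geq3$.
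\begin{enumerate}
\item $|\jb{g_\alpha,g_\beta}|\leq C_l\jb{y_\alpha-y_\beta}^{-l}\jb{p_\alpha-p_\beta}^{-l}$.
\item $|\jb{g_\alpha,f_{(y,p)}g_\beta}|\leq C_l\jb{y_\alpha-y}^{-l}\jb{y_\beta-y}^{-l}\jb{p_\alpha-p_\beta-p}^{-l}$. If $\alpha$ is not high, this holds with an extra factor $\jb{p_\alpha}^{-l}$, and likewise for $\beta$.
\item If $\alpha$ is high, then $hg_\alpha=d_\alpha g_\alpha+\sum_{\gamma\ \mathrm{high}}t_{\gamma\alpha}g_\gamma$, where $|t_{\gamma\alpha}|\leq\bar t_{\gamma\alpha}$ for a translation invariant $\bar t$ with
\[
\sum_\gamma\bar t_{\gamma\alpha}\,(1+|y_\gamma-y_\alpha|)^s\leq\tfrac12(d_\alpha-n).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Scalar products of periodized functions are sums of planar scalar products over $L\Z^2$. In a planar scalar product we can move one site to the origin by a magnetic translation. Integration by parts then gives, for $\xi'=(y',p')$, $\xi''=(y'',p'')$, finite $j$ and any $l$,
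\begin{align*}
|\jb{\Psi_{\xi'},\Psi_{\xi''}}|&\leq C_l\jb{y'-y''}^{-l}\jb{p'-p''}^{-l},\\
|\jb{\Psi_{\xi'},f_{(y,p)}\Psi_{\xi''}}|&\leq C_l\jb{y'-y}^{-l}\jb{y''-y}^{-l}\jb{p'-p''-p}^{-l},\\
|\jb{\Psi_{\xi'},P_j\Psi_{\xi''}}|&\leq C_{l,j}\jb{y'-y''}^{-l}\jb{p'}^{-l}\jb{p''}^{-l}.
\end{align*}
Thus the matrices of $P_0,\dots,P_K,P_\infty$ in the frame $(\Psi_\xi)$ all obey the first bound. Those of $P_0,\dots,P_K$ obey it with an extra factor $\jb{p'}^{-l}\jb{p''}^{-l}$. Multiplying these matrices proves (i) and (ii), for any $K$.

For (iii), consider on the Schwartz space the seminorm
\[
\mathfrak p(\zeta)=\sum_{y\in\eta\Z^2}\sum_{p\in\Lambda^*}(1+|y|)^s|\jb{\Psi^\circ_{y,p},\zeta}|,
\]
which is continuous, uniformly in $\eta$. Let
\[
\zeta_p=\big(h-n-1-|p|^2/2\big)\Psi^\circ_{0,p}=(2\eta)^{-1}\eu^{\iu p\cdot x}\,(p\cdot\Pi+h-n-1)\chi(\cdot/\eta).
\]
Integration by parts gives $\mathfrak p(\zeta_p)\leq C\jb p$, with $C$ independent of $K$. Choose $p_0$ so that this is at most $\frac12(1+|p|^2/2)$ for $|p|>p_0$.

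The oscillator $h_{\rm osc}=-\Delta+|x|^2/4$ commutes with $h$, and its powers define the Schwartz topology. Since $\|h_{\rm osc}^lP_\infty\zeta\|\leq K^{-1}\|h\,h_{\rm osc}^l\zeta\|$, we can choose $K$ so that $\mathfrak p(P_\infty\zeta_p)\leq1/2$ for all $|p|\leq p_0$.

Now $(h-d_\alpha)g_\alpha=P_\infty\Per\,\tau_{y_\alpha}\zeta$, where we take $\zeta=\zeta_{p_\alpha}$ if $|p_\alpha|>p_0$ and $\zeta=P_\infty\zeta_{p_\alpha}$ otherwise. Expand $\Per\,\tau_{y_\alpha}\zeta$ in the frame $(\Psi_\xi)$ and apply $P_\infty$. This gives (iii), with $\bar t_{\gamma\alpha}$ the sum of $|\jb{\Psi^\circ_{y,p_\gamma},\zeta}|$ over all representatives $y$ of $y_\gamma-y_\alpha$.
\end{proof}

We use this lemma with the exponent $s=s(\kappa)$ of Proposition~\ref{prop:coercive}, whose proof does not involve the frame. This fixes $K$.

\subsection{Spin-independent one-body operators}

For $B$ on $\hh$ we write $\di\Gamma(B)$ for the second quantization of $B\otimes1$. The occupation numbers of the levels in $\Phi$ are $o_j=\kappa$ for $j<n$, $o_n=m$, and $o_j=0$ for $j>n$ (including $j=\infty$). Let $O=\sum_jo_jP_j$ and
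\[
\ell(B)=\di\Gamma(B)-\tr(OB).
\]
All these operators commute with $N$ and with $SU(\kappa)$. The cyclotron energy, and the number of particles above and holes below the level $n$, are
\[
H_0=\sum_{j\geq0}(j-n)\,\ell(P_j),\qquad \Nex=\sum_{j>n}\ell(P_j)-\sum_{j<n}\ell(P_j).
\]
They satisfy
\begin{equation}\label{eq:Nex}
0\leq\Nex\leq H_0,\qquad \pm\big(N-\nu M-\ell(P_n)\big)\leq\Nex .
\end{equation}
We abbreviate $o_\alpha=o_{j_\alpha}$ and $\ell_{\alpha\beta}=\ell(\kb{g_\alpha}{g_\beta})$.

\section{Magnetic translations and the projected interaction}\label{sec:proj}

The interaction projected onto the $n$-th level is the bounded operator
\begin{equation}\label{eq:D}
D=\frac1{2L^2}\sum_{q\in\Gamma}\hat v(q)F_n(q)\,\ell(T_qP_n)^*\ell(T_qP_n)\geq0 .
\end{equation}
Its coefficients are known to be positive only for small $q$. We show that it nevertheless controls hopping between coherent states at any distance.

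\begin{proposition}\label{prop:coercive}
There is an exponent $s\ge0$, depending only on $\kappa$, such that for large $M$, all $\psi\in\F$ and all $k\in\Gamma$,
\[
\int_\T\Big(\|\ell(T_kR_y)\psi\|^2+|\jb{\psi,\ell(T_kR_y)\psi}|\Big)\,\di y\leq C\jb k^s\jb{\psi,D\psi}.
\]
\end{proposition}

\begin{proof}
For operators $B,B'$ on the range of $P_n$ we have $\ell([B,B'])=[\ell(B),\ell(B')]$ and $\|\ell(B)\|\leq2\kappa\|B\|_1$, where $\|\cdot\|_1$ is the trace norm. Hence
\begin{equation}\label{eq:lie}
\|\ell([B,B'])\psi\|\leq2\kappa\big(\|B\|_1\|\ell(B')\psi\|+\|B'\|_1\|\ell(B)\psi\|\big).
\end{equation}
Introduce the measure $\mm=M^{-1}\sum_{q\in\Gamma}\|\ell(T_qP_n)\psi\|^2\,\delta_q$ on $\R^2$. By \eqref{eq:D}, \eqref{eq:R} and Parseval's identity,
\begin{equation}\label{eq:Q}
\begin{gathered}
\jb{\psi,D\psi}=\frac1{4\pi}\int\hat vF_n\,\di\mm,\\
Q(k):=\int_\T\|\ell(T_kR_y)\psi\|^2\,\di y=2\pi\int\eu^{-|q-k|^2/2}\,\di\mm(q).
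\end{gathered}
\end{equation}

\noindent{\bf Step 1.} We show that $Q$ grows at most polynomially. A direct computation gives
\[
[T_{k'}R_{y+\tilde k},T_kR_y]=\|e_y\|^2\,T_{k'}T_kR_y-\jb{e_y,T_{k'}T_ke_y}\,R_{y+\tilde k}.
\]
By \eqref{eq:lie} and \eqref{eq:weyl}, it follows that $Q(k+k')\leq C_\kappa\big(Q(k)+Q(k')+Q(0)\big)$. Let $Q_a=\max_{|k|\leq a}Q(k)$. If $a\geq2$ and $M$ is large, each $k\in\Gamma$ with $|k|\leq a$ is a sum of two points of $\Gamma$ of norm at most $3a/4$. Thus $Q_a\leq3C_\kappa Q_{3a/4}$, and by iteration
\begin{equation}\label{eq:growth}
Q(k)\leq C\jb k^sQ_2,\qquad s=s(\kappa).
\end{equation}
By \eqref{eq:Q}, a unit ball centered at $q$ therefore has $\mm$-measure at most $C\jb q^sQ_2$. Inserting this back into \eqref{eq:Q}, we obtain for $a\geq8$
\[
Q_2\leq2\pi\,\mm(\{|q|\leq a\})+C\eu^{-a^2/8}Q_2 .
\]
Since $Q_2$ is finite, there is an $a=a(\kappa)$ with
\begin{equation}\label{eq:absorb}
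Q_2\leq4\pi\,\mm(\{|q|\leq a\}).
\end{equation}

\noindent{\bf Step 2.} Let $\mathcal O$ be the set of points of $\R^2$ which have a neighborhood $\mathcal U$ such that $\mm(\mathcal U)\leq C_{\mathcal U}\jb{\psi,D\psi}$ for all large $M$ and all $\psi$. This set is open, and it contains $0$ because $\hat v(0)F_n(0)>0$. We claim that it is closed under addition, so that $\mathcal O=\R^2$.

For $\zeta\in C_0^\infty(\R^2)$ put $B_y^\zeta=M^{-1}\sum_q\zeta(q)\eu^{-\iu q\cdot y}T_qP_n$. Then
\[
\int_\T\|\ell(B_y^\zeta)\psi\|^2\,\di y=2\pi\int|\zeta|^2\,\di\mm,\qquad B_y^\zeta=\int_\T\vartheta(y-y')R_{y'}\,\di y',
\]
where $\vartheta(y)=L^{-2}\sum_q\zeta(q)\eu^{|q|^2/4}\eu^{-\iu q\cdot y}$. By Poisson summation, $\vartheta$ is the periodization of a fixed Schwartz function. Hence $\|B_y^\zeta\|_1\leq C_\zeta$, uniformly in $y$ and $M$.

Let $q_1,q_2\in\mathcal O$ with $q_1+q_2\neq0$. Moving them slightly while keeping their sum fixed, we may assume that $\sin\phi(q_1,q_2)\neq0$. Choose $\zeta_i\geq0$ in $C_0^\infty$ with $\zeta_i(q_i)>0$. We take the supports so small that $\int\zeta_i^2\,\di\mm\leq C\jb{\psi,D\psi}$ and that $\sin\phi$ has a fixed sign on their product. By \eqref{eq:weyl}, $[B_y^{\zeta_1},B_y^{\zeta_2}]=B_y^{\zeta}$ with
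\[
\zeta(q)=-\frac{2\iu}M\sum_{k\in\Gamma}\zeta_1(k)\,\zeta_2(q-k)\sin\phi(k,q-k).
\]
As $M\to\infty$ this Riemann sum converges uniformly to a continuous function which does not vanish at $q_1+q_2$. On the other hand, \eqref{eq:lie} gives $\int|\zeta|^2\,\di\mm\leq C\int(\zeta_1^2+\zeta_2^2)\,\di\mm$. Thus $q_1+q_2\in\mathcal O$, as claimed.

By compactness, $\mm(\{|q|\leq a\})\leq C\jb{\psi,D\psi}$ for large $M$. Together with \eqref{eq:growth} and \eqref{eq:absorb}, this proves $Q(k)\leq C\jb k^s\jb{\psi,D\psi}$.

\noindent{\bf Step 3.} It remains to bound the expectation value. If $\varphi$ is a unit vector in the $n$-th level, then $\ell(\kb\varphi\varphi)$ is self-adjoint with integer spectrum. Therefore
\[
|\jb{\psi,\ell(\kb\varphi\varphi)\psi}|\leq\|\ell(\kb\varphi\varphi)\psi\|^2 .
\]
By polarization, $T_kR_y=\frac18\sum_{l=0}^3\iu^{-l}\kb{\varphi_l}{\varphi_l}$ with $\varphi_l=e_y+2\iu^lT_ke_y$, and $\|\varphi_l\|^2\geq\|e_y\|^2\geq1/2$. Each $\kb{\varphi_l}{\varphi_l}$ is a combination, with bounded coefficients, of $R_y$, $R_{y+\tilde k}$, $T_kR_y$ and $T_{-k}R_{y+\tilde k}$. Consequently
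\[
\int_\T|\jb{\psi,\ell(T_kR_y)\psi}|\,\di y\leq C\big(Q(0)+Q(k)+Q(-k)\big).\qedhere
\]
\end{proof}

\begin{corollary}\label{cor:D}
For large $M$ the following holds.
\begin{enumerate}
\item $\pm(N-\nu M)\leq\Nex+CD$.
\item If $j_\alpha=j_\beta=n$, then
\[
\sum_{z\in\Lambda}\Big(\|\ell_{\alpha+z,\beta+z}\psi\|^2+|\jb{\psi,\ell_{\alpha+z,\beta+z}\psi}|\Big)\leq C\jb{y_\alpha-y_\beta}^s\jb{\psi,D\psi}.
\]
\item $\ker\Nex\cap\ker D=\V$, and $\V$ carries the irreducible representation of $SU(\kappa)$ with $m$ rows of length $M$.
\end{enumerate}
\end{corollary}

\begin{proof}
(i) We have $\ell(P_n)=(2\pi)^{-1}\int_\T\ell(R_y)\,\di y$. Use Proposition~\ref{prop:coercive} with $k=0$, and \eqref{eq:Nex}.

(ii) By \eqref{eq:Rprop}, every operator $B$ on the $n$-th level can be written as
\begin{equation}\label{eq:resolution}
B=\frac1{2\pi M}\sum_{k\in\Gamma_0}\int_\T\frac{\jb{T_ke_y,Be_y}}{\|e_y\|^2}\,T_kR_y\,\di y .
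\end{equation}
For $B=\kb{g_\alpha}{g_\beta}$, the quotient is bounded by $C\jb{y+\tilde k-y_\alpha}^{-s-3}\jb{y-y_\beta}^{-s-3}$. This function has bounded total mass for the measure $M^{-1}\sum_k\int\di y$. We apply the Cauchy--Schwarz inequality to the first term in (ii) and the triangle inequality to the second. After summing over $z$, Proposition~\ref{prop:coercive} bounds the left side of (ii) by
\[
\frac CM\sum_{k\in\Gamma_0}\jb{\tilde k-y_\alpha+y_\beta}^{-s-3}\jb k^s\jb{\psi,D\psi}\leq C\jb{y_\alpha-y_\beta}^s\jb{\psi,D\psi}.
\]

(iii) The kernel of $\Nex$ is a copy of the Fock space $\bigwedge(\Co^M\otimes\Co^\kappa)$ of the $n$-th level. By Proposition~\ref{prop:coercive} and \eqref{eq:resolution}, $D\psi=0$ holds exactly when $\ell(B)\psi=0$ for all $B$ on this level. This says that $U(M)$ acts on $\psi$ by the character $\det^m$. Skew Howe duality \cite{Howe} states that $\bigwedge(\Co^M\otimes\Co^\kappa)$ is the direct sum, over all Young diagrams $\mathsf Y$ with at most $M$ rows and $\kappa$ columns, of the products $V^{U(M)}_{\mathsf Y}\otimes V^{U(\kappa)}_{\mathsf Y^t}$ of irreducible representations. The character $\det^m$ has $M$ rows of length $m$. So the common kernel is irreducible, with the stated diagram. It contains $\Phi$, hence it equals $\V$.
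\end{proof}

\section{The normal form}\label{sec:normal}

Operator identities in this section are meant on each $N$-particle subspace, and ``$\const$'' is a number which does not depend on $N$ but may depend on the other parameters.

\subsection{Letters, words and expansions}

A \emph{letter} is either a \emph{regular} letter $\ell_{\alpha\beta}$ or an \emph{ultraviolet} letter $\omega_\xi=\di\Gamma(P_\infty f_\xi P_\infty)$. We have $\|\ell_{\alpha\beta}\|\leq2\kappa$, and $\|\omega_\xi\|\leq N$ on $N$ particles. The \emph{degree} of $\ell_{\alpha\beta}$ is $o_\beta-o_\alpha$, and that of $\omega_\xi$ is $0$. A letter is \emph{raising}, \emph{neutral} or \emph{lowering} if its degree is positive, zero or negative. The neutral letters with $j_\alpha=j_\beta=n$ are called \emph{soft}. The adjoint of a letter is a letter of opposite degree, and letters which are not raising annihilate $\Phi$.

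The commutators are
\begin{align}
[\ell_{\alpha\beta},\ell_{\gamma\delta}]&=\jb{g_\beta,g_\gamma}\,\ell_{\alpha\delta}-\jb{g_\delta,g_\alpha}\,\ell_{\gamma\beta}+(o_\alpha-o_\beta)\jb{g_\beta,g_\gamma}\jb{g_\delta,g_\alpha},\label{eq:comm1}\\
[\omega_\xi,\ell_{\alpha\beta}]&=\sum_{\gamma\ \mathrm{high}}\Big(1_{\alpha\ \mathrm{high}}\jb{g_\gamma,f_\xi g_\alpha}\,\ell_{\gamma\beta}-1_{\beta\ \mathrm{high}}\jb{g_\beta,f_\xi g_\gamma}\,\ell_{\alpha\gamma}\Big).\label{eq:comm2}
\end{align}
In \eqref{eq:comm1} we omit the terms which vanish because two indices belong to different levels. Degrees then add under commutation, and the scalar term occurs only between a raising and a lowering letter. Commutators of products are always expanded by the Leibniz rule, first in the left argument and then in the right one.

A \emph{word} $w$ is a formal product of $|w|\geq1$ letters, at most one of which is ultraviolet. Its \emph{sites} are the points $y_\alpha,y_\beta$ of its regular letters, together with $y$ if it contains $\omega_{(y,p)}$. Two classes of words matter to us.
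\begin{itemize}
\item A word is \emph{admissible} if all its letters are raising, and no index occurs more than $\kappa$ times as a left index or more than $\kappa$ times as a right index.
\item A word is \emph{good} if its first letter is not lowering and its last letter is not raising. The adjoint of a good word is good.
\end{itemize}

An \emph{expansion} is a formal sum $X=\sum_wc(w)w$. We call it admissible, or good, if all its words are. With $\varrho(w)=\eu^{r|w|}(1+\operatorname{diam}w)^s$, where $\operatorname{diam}w$ is the diameter of the set of sites, we define
\[
\|X\|_{r,i}=\sum_{[w]}\Big(\max_{z\in\Lambda}|c(w+z)|\Big)\,|w|^i\varrho(w),\qquad \|X\|_r=\|X\|_{r,0}.
\]
The sum runs over the translation classes of words. Clearly
\begin{equation}\label{eq:cauchy}
\|X\|_{r-\delta,i}\leq C_i\,\delta^{-i}\|X\|_r .
\end{equation}
We always take $r\in[r_*,r_*+1]$, where $r_*\geq\log(2\kappa)$ is fixed in Lemma~\ref{lem:order}. An expansion of finite norm then converges absolutely on each $N$-particle subspace, and we use the same symbol for the resulting operator. If it has no ultraviolet letters, its norm on $\F$ is at most $|\Lambda|\,\|X\|_r$.

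We will rewrite words as combinations $\sum_{w'}t(w')w'+\const$. The rules for doing so commute with translations of the labels, and Lemma~\ref{lem:frame} provides translation invariant bounds $\bar t$ for $|t|$. We call $\sum_{w'}\bar t(w')\varrho(w')$ the \emph{cost} of the combination. To bound the norm of a rewritten expansion, it suffices to replace each $\varrho(w)$ by the corresponding cost. The constants generated in this way are summable, as one sees by evaluating the identities on the vacuum.

Two estimates on commutators will be used repeatedly. Let $w$ have only regular letters. In $[\ell_{\alpha\beta},w]$, multiply the modulus of each coefficient by $(1+d)^s$, where $d$ is the distance between the two contracted sites. By Lemma~\ref{lem:frame}(i), these numbers add up to at most
\[
k(\ell_{\alpha\beta},w):=C\sum_{\gamma\text{ in }w}\ \sum_{\delta\in\{\alpha,\beta\}}\jb{y_\gamma-y_\delta}^{-3}\jb{p_\gamma-p_\delta}^{-3},
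\]
where the indices of $w$ are counted with multiplicity. For every regular letter $B$,
\begin{equation}\label{eq:pauli}
\sum_{z\in\Lambda}k(B+z,w)\leq C|w|,\qquad\text{and}\qquad k(B,w)\leq C\quad\text{if $w$ is admissible}.
\end{equation}
Next, each word in $[\omega_{(y,p)},w]$ arises by replacing one high index $\alpha$ of $w$ with a high index $\gamma$. By Lemma~\ref{lem:frame}(ii), its coefficients satisfy
\begin{equation}\label{eq:uv}
\sum\bar t\,(1+|y_\alpha-y|)^s(1+|y_\gamma-y|)^s\leq C\,n_y(w),\qquad n_y(w):=\sum_{\alpha\text{ high in }w}\jb{y_\alpha-y}^{-3}.
\end{equation}
We define $n_y(w)$ by the same formula for all words. Note that $n_y(w)\leq2|w|$ and $\sum_yn_y(w)\leq C|w|$.

\begin{lemma}\label{lem:comm}
If $S$ has no ultraviolet letters, then $[X,S]$ is a constant plus an expansion with $\|[X,S]\|_r\leq C\|X\|_{r,1}\|S\|_{r,1}$.
\end{lemma}

\begin{proof}
Let $w'$ be a word of $X$ and $w$ a word of $S$. A word in $[w'+z,w]$ has fewer than $|w'|+|w|$ letters. Its diameter is at most $\operatorname{diam}w'+\operatorname{diam}w$, plus the distances which are weighted in \eqref{eq:pauli} and \eqref{eq:uv}. Summing over the letters of $w'$ and over $z$ gives a cost of at most $C|w'||w|\varrho(w')\varrho(w)$.
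\end{proof}

The next lemma puts words in order without decreasing $r$.

\begin{lemma}\label{lem:order}
If $r_*$ is large enough, every word $w$ can be rewritten as a constant plus a combination of admissible words and of words whose last letter is not raising. None of these words is longer than $w$. Moreover:
\begin{enumerate}
\item The cost is at most $2\varrho(w)$ if $w$ has no ultraviolet letter. It is at most $C(1+n_y(w))\varrho(w)$ if $w$ has an ultraviolet letter at the site $y$.
\item If all letters of $w$ are raising, only admissible words occur, and the cost is at most $\varrho(w)$.
\item If the first letter of $w$ is not lowering, only admissible and good words occur, and there is no constant.
\end{enumerate}
\end{lemma}

\begin{proof}
We use induction on the length of $w=B_1\cdots B_l$. If $w$ is admissible, or if $B_l$ is not raising, we leave $w$ unchanged. Otherwise let $i$ be the largest position such that $B_i\cdots B_l$ is not admissible. Write $w=w_1B_iw_2$, where $w_2$ is admissible and $w_1$ may be empty.

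\emph{Case 1: $B_i$ is not raising.} We write $w=w_1w_2B_i+w_1[B_i,w_2]$. The first word has the required form and the weight $\varrho(w)$.

\emph{Case 2: $B_i$ is raising.} Then $\kappa+1$ letters of $B_iw_2$ share the same left index, or the same right index. A raising letter equals $\sum_{\sigma=1}^\kappa a^*_\sigma(g_\alpha)a_\sigma(g_\beta)$ with $g_\alpha\perp g_\beta$. The product of these $\kappa+1$ letters thus contains $\kappa+1$ creation operators, or $\kappa+1$ annihilation operators, of one orbital, and they anticommute with all the other factors. Hence this product is zero. We move these letters to the right until they are adjacent to the last of them. Each of them crosses only letters of $w_2$, and only the commutator terms survive.

Suppose that $B_i$ is regular. In both cases the commutator terms are shorter than $w$, and their indices are among those of $w$. So neither the diameter nor $n_y$ increases. By \eqref{eq:pauli} their cost is at most $C\eu^{-r}\varrho(w)$, with $C$ independent of $r$. We fix $r_*$ so that $C\eu^{-r_*}\leq1/2$, and apply the induction hypothesis to these terms.

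If $w$ has no ultraviolet letter, the total cost is at most $\varrho(w)+\frac12\cdot2\varrho(w)$. If all its letters are raising, only Case 2 occurs and the commutator terms again consist of raising letters. This proves (ii). If $w_1$ contains an ultraviolet letter, the total cost is at most $\varrho(w)+\frac12C'(1+n_y(w))\varrho(w)$, where $C'$ is the constant in (i). This closes the induction provided that $C'\geq2$.

Suppose now that $B_i$ is ultraviolet. The commutator terms then have only regular letters, and they cost at most $Cn_y(w)\varrho(w)$ by \eqref{eq:uv}. The total cost is at most $(1+2Cn_y(w))\varrho(w)$, which completes (i).

For (iii), note that the first letter is untouched if $i>1$. If $i=1$, then $B_1$ is raising or neutral. All commutator terms then consist of raising letters, and in Case 1 the word $w_2B_1$ is good.
\end{proof}

\begin{corollary}\label{cor:order}
An expansion $X$ which represents a self-adjoint operator can be rewritten as $\const+Z+Z^*+G$, with $Z$ admissible, $G$ good and self-adjoint, and $\|Z\|_{r,2}+\|G\|_{r,2}\leq C\|X\|_{r,4}$.
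\end{corollary}

\begin{proof}
Apply Lemma~\ref{lem:order} to $X^*$ and take adjoints. This gives a constant, the adjoint of an admissible expansion, and words whose first letter is not lowering. Apply Lemma~\ref{lem:order}(iii) to the latter words. Each application costs at most a factor $C|w|$. Finally, average the result with its adjoint.
\end{proof}

\subsection{Good words are relatively bounded}

\begin{lemma}\label{lem:good}
Let $\psi$ be an $N$-particle vector in the domain of $H_0$, and put $\mathsf H=\jb{\psi,H_0\psi}$ and $\mathsf D=\jb{\psi,D\psi}$. Every good expansion $G$ satisfies
\[
|\jb{\psi,G\psi}|\leq C\|G\|_{r,1}(\mathsf H+\mathsf D).
\]
If every word of $G$ has length at most two and contains a letter which is not soft, then $|\jb{\psi,G\psi}|\leq C\|G\|_r\big(\mathsf H+\sqrt{\mathsf H\mathsf D}\big)$.
\end{lemma}

\begin{proof}
Let $B$ be a letter which is neither raising nor soft. We claim that
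\begin{equation}\label{eq:hard}
\sum_{z\in\Lambda}\|(B+z)\psi\|^2\leq C\mathsf H,\qquad\text{and}\qquad\sum_{z\in\Lambda}|\jb{\psi,(B+z)\psi}|\leq C\mathsf H\quad\text{if $B$ is neutral},
\end{equation}
where, as before, $B+z$ is the translated letter.

If $B=\ell_{\alpha\beta}$, then $o_\beta=0$ or $o_\alpha=\kappa$. In the first case $B=\sum_\sigma a_\sigma^*(g_\alpha)a_\sigma(g_\beta)$, and in the second $B=-\sum_\sigma a_\sigma(g_\beta)a_\sigma^*(g_\alpha)$. By the frame property, $\sum_{z,\sigma}\|a_\sigma(g_{\beta+z})\psi\|^2$ in the first case and $\sum_{z,\sigma}\|a^*_\sigma(g_{\alpha+z})\psi\|^2$ in the second are at most $\jb{\psi,\Nex\psi}$. For a neutral letter the same bound applies to both indices. This proves \eqref{eq:hard} for regular letters.

An ultraviolet letter acts only on the tensor factor $\F_\infty$ of $\F$ which belongs to the range of $P_\infty$. There $\omega_{(y,p)}=J^*\di\Gamma(f_{(y,p)})J$, where $J\colon\F_\infty\to\F$ is the inclusion. The multiplication operator $\di\Gamma(f_{(y,p)})$ is bounded pointwise by the number $N_y$ of particles in the square $y+(-\eta,\eta)^2$. Since $N_y\leq N_y^2$, it suffices to show that $\sum_yJ^*N_y^2J\leq C\,\di\Gamma((h-n)P_\infty)$.

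After a gauge transformation, the vector potential is uniformly bounded on the square. So the form $\int(|\Pi\varphi|^2+|\varphi|^2)$ on the square dominates a fixed multiple of the Neumann form $\int(|\nabla\varphi|^2+|\varphi|^2)$. In two dimensions, the $i$-th eigenvalue of the latter is at least a constant times $i$. Fix which particles lie in the square, and fix the coordinates of the others. The Pauli principle then shows that the particles in the square have energy at least a constant times $N_y^2$. The squares have bounded overlap, so $\sum_yN_y^2\leq C\,\di\Gamma(\Pi^2+1)$. As $\Pi^2+1\leq C(h-n)$ on the range of $P_\infty$, the claim \eqref{eq:hard} follows.

For soft letters, Corollary~\ref{cor:D}(ii) gives \eqref{eq:hard} with $(1+\operatorname{diam}B)^s\mathsf D$ in place of $\mathsf H$.

Now let $w=B_1\cdots B_l$ be good. If $l=1$, it is a neutral letter and the above applies. If an ultraviolet letter stands strictly inside $w$, we commute it to the right end. By \eqref{eq:comm2} and \eqref{eq:uv}, this produces good words at a cost of at most $C|w|\varrho(w)$. We may therefore assume that all inner letters are regular, and then
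\[
|\jb{\psi,w\psi}|\leq(2\kappa)^{l-2}\,\|B_1^*\psi\|\,\|B_l\psi\| .
\]
Neither $B_1^*$ nor $B_l$ is raising. Summing over translations with the Cauchy--Schwarz inequality proves both statements.
\end{proof}

\subsection{Expansion of the Hamiltonian}

By the partition of unity and Fourier series on each square, every $\varphi\in C^3(\T)$ can be written as $\sum_\xi c_\xi f_\xi$ with $|c_{(y,p)}|\leq C\|\varphi\|_{C^3}\jb p^{-3}$. In the same way,
\begin{equation}\label{eq:vexp}
v_L(x-x')=\sum_{\xi,\xi'}c_{\xi\xi'}f_\xi(x)f_{\xi'}(x'),\qquad|c_{\xi\xi'}|\leq C\jb{y-y'}^{-s-3}\jb p^{-3}\jb{p'}^{-3}.
\end{equation}
We keep apart the interaction among the high levels,
\[
W=\frac12\sum_{\xi,\xi'}c_{\xi\xi'}\,\omega_\xi\omega_{\xi'}=\frac1{2L^2}\sum_{q\in\Gamma}\hat v(q)\,\di\Gamma(P_\infty\eu^{\iu q\cdot x}P_\infty)^*\,\di\Gamma(P_\infty\eu^{\iu q\cdot x}P_\infty)\geq0 .
\]
It vanishes on $\ker\Nex$. We also set
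\[
\mu_L=n+\lambda\bigg(\frac{\nu\hat v(0)}{2\pi}-\frac1{2L^2}\sum_{q\in\Gamma}\hat v(q)\Big(F_n+2\sum_{j<n}F_j\Big)(q)\bigg).
\]

\begin{lemma}\label{lem:start}
There are $c_0,C_0>0$ such that, for large $M$, $\lambda>0$ and $\|u\|_{C^3}\leq c_0\lambda$,
\[
H-\mu_LN=\const+H_0+\lambda W+G_0+Z_0+Z_0^* ,
\]
where $Z_0$ is admissible, $G_0$ is good and self-adjoint, and
\[
\|Z_0\|_{r_*+1}+\|G_0\|_{r_*+1,2}\leq C_0\lambda,\qquad G_0\geq\tfrac34\lambda D-C_0\lambda H_0 .
\]
\end{lemma}

\begin{proof}
By \eqref{eq:vexp}, the pair interaction equals $\frac12\sum c_{\xi\xi'}\di\Gamma(f_\xi)\di\Gamma(f_{\xi'})-\frac12v_L(0)N$. We insert $\di\Gamma(f)=\ell(f)+\int_\T f\rho_\Phi$, where the density $\rho_\Phi(x)=O(x,x)$ tends uniformly to $\nu/2\pi$ as $M\to\infty$. Using $v_L(0)=L^{-2}\sum_q\hat v(q)$, we obtain
\begin{equation}\label{eq:Hexp}
H-\mu_LN=\const+H_0+\frac\lambda2\sum_{\xi,\xi'}c_{\xi\xi'}\,\ell(f_\xi)\ell(f_{\xi'})-\lambda\sigma_L\,\ell(1)+\ell(u_1),
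\end{equation}
where
\[
\sigma_L=\frac1{2L^2}\sum_{q\in\Gamma}\hat v(q)\Big(\sum_{j>n}F_j-\sum_{j<n}F_j\Big)(q),\qquad u_1=u+\lambda\,v_L*\Big(\rho_\Phi-\frac\nu{2\pi}\Big).
\]
Here $|\sigma_L|\leq C$, and $\|u_1\|_{C^3}\leq2c_0\lambda$ for large $M$. We expand $1$ and $u_1$ in the $f_\xi$, and substitute
\[
\ell(f_\xi)=\omega_\xi+\sum_{\alpha,\beta\text{ not both high}}\jb{g_\alpha,f_\xi g_\beta}\,\ell_{\alpha\beta}.
\]
By Lemma~\ref{lem:frame}(ii), these coefficients are summable against any power of $|y_\alpha-y|+|y_\beta-y|$, uniformly in $\xi$. The products of two ultraviolet letters give $\lambda W$. What remains of the last three terms of \eqref{eq:Hexp} is an expansion in words of length one or two, of norm at most $C\lambda$.

We commute the two letters in the words of type (lowering, raising), (lowering, neutral) and (neutral, raising). After this, every word is good, admissible, or the adjoint of an admissible word. Averaging with the adjoint gives the stated form and the norm bounds.

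It remains to identify the words made only of soft letters. By \eqref{eq:form}, those of length two add up to $\lambda D$. Those of length one come from $\ell(u_1)$, from $\ell(1)$, and from the commutators of a lowering with a raising letter. To compute the last contribution, let $B_q=\sum_{o_j<o_{j'}}P_j\eu^{\iu q\cdot x}P_{j'}$. These commutators add up to
\[
\frac\lambda{2L^2}\sum_{q\in\Gamma}\hat v(q)\,\ell([B_q^*,B_q])+\const .
\]
By \eqref{eq:form}, $P_n[B_q^*,B_q]P_n=\big(\sum_{j>n}F_j-\sum_{j<n}F_j\big)(q)P_n$. Their soft part is thus $\lambda\sigma_L\ell(P_n)$, which cancels the soft part of $-\lambda\sigma_L\ell(1)$.

As an operator, therefore, $G_0=\lambda D+G_{\rm a}+G_{\rm b}$. Here $G_{\rm b}$ consists of the neutral letters of $\ell(u_1)$ and has norm at most $Cc_0\lambda$. The expansion $G_{\rm a}$ has norm at most $C\lambda$ and falls under the second statement of Lemma~\ref{lem:good}. That lemma gives
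\[
\jb{\psi,G_0\psi}\geq\lambda\mathsf D-C\lambda\big(\mathsf H+\sqrt{\mathsf H\mathsf D}\big)-Cc_0\lambda(\mathsf H+\mathsf D).
\]
For small $c_0$, the right side is at least $\frac34\lambda\mathsf D-C_0\lambda\mathsf H$.
\end{proof}

\subsection{Removing the raising terms}

For an admissible word $w=\ell_{\alpha_1\beta_1}\cdots\ell_{\alpha_l\beta_l}$ define its energy by $\epsilon(w)=\sum_i(d_{\alpha_i}-d_{\beta_i})$. Each $\beta_i$ has level at most $n$, and each summand is at least $1$. If $\alpha_i$ is high, the summand is at least $d_{\alpha_i}-n=1+|p_{\alpha_i}|^2/2$.

Suppose that $a$ high indices of $w$ sit at one site. They carry at least $a/\kappa$ different momenta of the two-dimensional lattice $\Lambda^*$, so they contribute at least a constant times $a^2$ to $\epsilon(w)$. With Young's convolution inequality we get
\begin{equation}\label{eq:energy}
|w|\leq\epsilon(w),\qquad\sum_{y\in\Lambda}n_y(w)^2\leq C\epsilon(w).
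\end{equation}

\begin{lemma}\label{lem:linear}
Let $Z=\sum_wc(w)w$ be admissible, let $G$ be good, and put $Y=-\sum_wc(w)\epsilon(w)^{-1}w$. Then $\|Y\|_{r,1}\leq\|Z\|_r$ and
\[
Z+[H_0+\lambda W+G,Y]=Z'+G',
\]
where $Z'$ is admissible, $G'$ is good, and
\[
\|Z'\|_r\leq\big(\tfrac12+C\lambda+C\|G\|_{r,2}\big)\|Z\|_r,\qquad\|G'\|_r\leq C\big(\lambda+\|G\|_{r,2}\big)\|Z\|_r .
\]
\end{lemma}

\begin{proof}
The bound on $Y$ follows from \eqref{eq:energy}. Fix an admissible word $w$.

\noindent{\bf Step 1: $H_0$.} For a raising letter $\ell_{\alpha\beta}$, Lemma~\ref{lem:frame}(iii) gives
\[
[H_0,\ell_{\alpha\beta}]=(d_\alpha-d_\beta)\,\ell_{\alpha\beta}+1_{\alpha\ \mathrm{high}}\sum_\gamma t_{\gamma\alpha}\,\ell_{\gamma\beta}.
\]
Replacing $\alpha$ with $\gamma$ increases the diameter of a word by at most $|y_\gamma-y_\alpha|$. So $[H_0,w]-\epsilon(w)w$ is a combination of words of raising letters, with cost at most $\frac12\epsilon(w)\varrho(w)$. By Lemma~\ref{lem:order}(ii), $Z+[H_0,Y]$ can be rewritten as an admissible expansion of norm at most $\frac12\|Z\|_r$.

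\noindent{\bf Step 2: $W$.} We use the identity
\[
[\omega_\xi\omega_{\xi'},w]=[\omega_\xi,[\omega_{\xi'},w]]+[\omega_{\xi'},w]\,\omega_\xi+[\omega_\xi,w]\,\omega_{\xi'} .
\]
The last two terms consist of good words. By \eqref{eq:uv} and \eqref{eq:vexp}, their sum against $c_{\xi\xi'}$ costs at most $C\sum_yn_y(w)\varrho(w)\leq C|w|\varrho(w)$. The double commutator consists of words of raising letters. The inner commutator changes one index, so it increases $n_y$ by at most one. The cost of the double commutators is therefore at most
\[
C\sum_{y,y'}\jb{y-y'}^{-3}\,n_{y'}(w)\big(n_y(w)+1\big)\varrho(w)\leq C\epsilon(w)\varrho(w),
\]
by \eqref{eq:energy}. Lemma~\ref{lem:order}(ii) makes these words admissible at no further cost.

\noindent{\bf Step 3: $G$.} Let $w'=B_1\cdots B_l$ be good. Then $[w',w]=\sum_iB_1\cdots B_{i-1}[B_i,w]B_{i+1}\cdots B_l$. No word in this sum begins with a lowering letter. This is clear for $i>1$, and for $i=1$ it holds because $[B_1,w]$ consists of raising letters. By Lemma~\ref{lem:order}(iii), we can rewrite $[w',w]$ in terms of admissible and good words. We sum the resulting costs over all translates $w'+z$, for fixed $i$.

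If $w'$ has no ultraviolet letter, or if $B_i$ is that letter, the $i$-th term contains only regular letters. By \eqref{eq:pauli}, \eqref{eq:uv} and Lemma~\ref{lem:order}(i), the sum is then at most $C|w|\varrho(w')\varrho(w)$. If $B_i$ is regular and $w'$ has an ultraviolet letter at $y$, the sum is at most
\[
C\sum_{z\in\Lambda}k(B_i+z,w)\big(1+2|w'|+n_{y+z}(w)\big)\varrho(w')\varrho(w)\leq C|w'||w|\,\varrho(w')\varrho(w).
\]
Here we used the first bound of \eqref{eq:pauli} for the terms $1+2|w'|$. For the last term we used the second bound of \eqref{eq:pauli} together with $\sum_zn_{y+z}(w)\leq C|w|$. Summing over $i$ gives at most $C|w'|^2\varrho(w')\,\epsilon(w)\varrho(w)$.

The factor $\epsilon(w)$ in Steps 2 and 3 is cancelled by the denominator in $Y$, and the lemma follows.
\end{proof}

\begin{proposition}\label{prop:iteration}
Under the assumptions of Lemma~\ref{lem:start}, let $\lambda$ be below a threshold which does not depend on $M$. Then there is a norm convergent sequence of unitaries $U_k$ on $\F$, which commute with $N$ and $SU(\kappa)$ and preserve the domain of each $H_N$, such that
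\begin{equation}\label{eq:Hk}
U_k^*(H-\mu_LN)U_k=E^{(k)}+H_0+\lambda W+G_k+Z_k+Z_k^* .
\end{equation}
Here $E^{(k)}\in\R$, $Z_k$ is admissible, $G_k$ is good and self-adjoint, and
\[
\|Z_k\|_{r_*}\leq C_0\lambda\,(3/4)^k,\qquad\|G_k-G_0\|_{r_*,2}\leq C\lambda^2 .
\]
\end{proposition}

\begin{proof}
Let $\delta_k=(k+2)^{-2}$, $r_0=r_*+1$ and $r_{k+1}=r_k-\delta_k$, so that $r_k>r_*$ for all $k$. Put $\varepsilon_k=C_0\lambda(3/4)^k$. We prove \eqref{eq:Hk} by induction, together with
\begin{equation}\label{eq:induction}
\|Z_k\|_{r_k}\leq\varepsilon_k,\qquad\|G_k\|_{r_k,2}\leq2C_0\lambda .
\end{equation}
The case $k=0$, with $U_0=1$, is Lemma~\ref{lem:start}. Given $Z_k$ and $G_k$, take $Y,Z',G'$ from Lemma~\ref{lem:linear} with $r=r_k$, and set
\[
S=Y-Y^*,\qquad U_{k+1}=U_k\eu^S .
\]
The expansions of $Y$ and $[H_0,Y]$ converge in operator norm, and $H_0$ is closed. Hence $Y$, and by duality $Y^*$, preserve the domain of $H_0$ and have bounded commutators with it. The same is then true of $\eu^S$. All other terms of \eqref{eq:Hk} are bounded at fixed $N$, so conjugation by $\eu^S$ is given by its Lie series.

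Write $\operatorname{ad}X=[X,S]$. Since $H_0+\lambda W+G_k$ is self-adjoint,
\[
X_k:=\operatorname{ad}(H_0+\lambda W+G_k)=(Z'+G'-Z_k)+(Z'+G'-Z_k)^*,\qquad\|X_k\|_{r_k}\leq C\varepsilon_k .
\]
Conjugating \eqref{eq:Hk} therefore gives
\[
E^{(k)}+H_0+\lambda W+G_k+(Z'+G')+(Z'+G')^*+\mathcal R,
\]
with the self-adjoint remainder
\[
\mathcal R=\sum_{i\geq1}\bigg(\frac{\operatorname{ad}^i(Z_k+Z_k^*)}{i!}+\frac{\operatorname{ad}^iX_k}{(i+1)!}\bigg).
\]
We have $\|S\|_{r_k,1}\leq2\varepsilon_k$. Apply Lemma~\ref{lem:comm} and \eqref{eq:cauchy} $i$ times, each time decreasing $r$ by $\delta_k/2i$. Up to additive constants in the operators, this gives
\[
\|\operatorname{ad}^iX\|_{r_k-\delta_k/2}\leq(Ci\varepsilon_k/\delta_k)^i\,\|X\|_{r_k}.
\]
Now $i^i\leq\eu^ii!$ and $\sup_k\varepsilon_k\delta_k^{-5}\leq C\lambda$. For small $\lambda$ it follows that $\|\mathcal R\|_{r_k-\delta_k/2}\leq C\varepsilon_k^2/\delta_k$, and so $\|\mathcal R\|_{r_{k+1},4}\leq C\varepsilon_k^2\delta_k^{-5}$.

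Write $\mathcal R=\const+Z''+(Z'')^*+G''$ by Corollary~\ref{cor:order}, and define
\[
Z_{k+1}=Z'+Z'',\qquad G_{k+1}=G_k+G'+(G')^*+G'' .
\]
Then \eqref{eq:Hk} holds for $k+1$. By Lemma~\ref{lem:linear} and \eqref{eq:cauchy},
\begin{align*}
\|Z_{k+1}\|_{r_{k+1}}&\leq\big(\tfrac12+C\lambda+C\varepsilon_k\delta_k^{-5}\big)\varepsilon_k\leq\tfrac34\varepsilon_k,\\
\|G_{k+1}-G_k\|_{r_{k+1},2}&\leq C\lambda\varepsilon_k\delta_k^{-2}+C\varepsilon_k^2\delta_k^{-5}
\end{align*}
for small $\lambda$, with constants independent of $k$. The right side of the last line sums over $k$ to at most $C\lambda^2$. This proves \eqref{eq:induction} for $k+1$, and the bound on $G_k-G_0$. Finally, the operator norm of $S$ is at most $2|\Lambda|\varepsilon_k$. This is summable in $k$, so $U_k$ converges in norm.
\end{proof}

\subsection{Proof of Theorem~\ref{thm1}}

\begin{proof}
Let $U=\lim_kU_k$. The operators $H_0$, $W$, $G_k$ and $Z_k^*$ annihilate $\Phi$. By \eqref{eq:Hk},
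\[
(H-\mu_LN-E^{(k)})\,U_k\Phi=U_kZ_k\Phi\longrightarrow0 .
\]
Pairing with a vector in the domain of $H_{\nu M}$ which is not orthogonal to $U\Phi$ shows that $E^{(k)}$ has a limit $E$. Since $H_{\nu M}$ is closed, $(H-\mu_LN)U\Phi=EU\Phi$. By $SU(\kappa)$ invariance, every vector of $U\V$ solves the same equation.

We now combine $W\geq0$ with Lemma~\ref{lem:start}, and apply Lemma~\ref{lem:good} to $G_k-G_0$. This gives
\begin{align*}
U_k^*(H-\mu_LN-E^{(k)})U_k&\geq(1-C_0\lambda)H_0+\tfrac34\lambda D-C\lambda^2(H_0+D)-2|\Lambda|\varepsilon_k\\
&\geq\tfrac12(\Nex+\lambda D)-2|\Lambda|\varepsilon_k
\end{align*}
for $\lambda\leq\lambda_0$, where $\lambda_0\leq1$ does not depend on $M$. Letting $k\to\infty$ at fixed $M$ and $N$, we arrive at
\begin{equation}\label{eq:main}
H-\mu_LN-E\ \geq\ \tfrac12\,U(\Nex+\lambda D)U^* .
\end{equation}

(i) By \eqref{eq:main}, $E$ is the lowest eigenvalue of $H-\mu_LN$, and so $E=E_{\nu M}-\mu_L\nu M$. By Corollary~\ref{cor:D}(iii), its eigenspace is exactly $U\V$, and it carries the stated representation.

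(ii) By \eqref{eq:main} and Corollary~\ref{cor:D}(i), there is a $c_1>0$ with
\[
E_N-E_{\nu M}\geq\mu_L(N-\nu M)+c_1\lambda|N-\nu M|\qquad\text{for all }N .
\]
In the original units $\mu_L$ becomes $2b\mu_L+b$. By the convergence of Riemann sums, $(2b\mu_L+b-\mu_*(b,\lambda))/\lambda$ tends to zero as $M\to\infty$, uniformly in $b\in I$ and $\lambda$. This proves \eqref{eq:cusp} for small $c$ and large $M_0$.

(iii) The lower bound follows from (ii). For the upper bound, let $\varphi$ be a unit vector in the $n$-th level, and put $\psi_+=a_\kappa^*(\varphi)\Phi$ and $\psi_-=a_1(\varphi)\Phi$. These unit vectors lie in $\ker\Nex$, so $H_0$ and $W$ vanish on them. Since $\ell(T_qP_n)\Phi=0$, we have $\|\ell(T_qP_n)\psi_\pm\|=1$, and hence $\jb{\psi_\pm,D\psi_\pm}\leq C$. Lemma~\ref{lem:good} now gives $|\jb{\psi_\pm,G_k\psi_\pm}|\leq C\lambda$. Using $\psi_\pm$ as trial states in \eqref{eq:Hk} and letting $k\to\infty$, we get $E_{\nu M\pm1}-\mu_L(\nu M\pm1)\leq E+C\lambda$. Adding these two inequalities proves the claim.
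\end{proof}

\section{Quantization of the Hall conductivity at zero temperature}\label{sec:hall}

We return to the original units and to general $\theta$. The spaces $\hh$ form a Hilbert bundle over the torus of boundary conditions, with local trivializations given by multiplication with $\eu^{-\iu\theta\cdot x/L}$. In these trivializations, $\theta$ enters \eqref{eq:H} by shifting the momentum by $-\theta/L$. So $H_N$ is an analytic family in $\theta$, with a fixed domain and compact resolvent.

We use two classical facts \cite{NTW,AS}. First, if the lowest eigenvalue of such a family is simple for all $\theta$, then its Kubo Hall conductance, averaged over $\theta$, is $1/2\pi$ times the Chern number of the line bundle of ground states. Second, the Slater determinants of one filled spinless Landau level form a line bundle of Chern number $1$.

\subsection{Proof of Theorem~\ref{thm2}}

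\begin{proof}
(i) The set is open because $\mu_*$ is continuous in $b$. On this set, \eqref{eq:cusp} shows that $N=\nu M$ is the only minimizer of $E_N-\mu N$. The density is thus $\nu M/L^2=\nu b/2\pi$, for every $M\geq M_0$.

(ii) Consider the invariant sector with $(n+1)M$ particles in each of the first $m$ internal states and $nM$ particles in each of the others. It meets the representation in Theorem~\ref{thm1}(i) exactly in its line of highest weight vectors.

Replace $(\lambda,u)$ by $(t\lambda,tu)$ with $0\leq t\leq1$. For $t>0$ the hypotheses of Theorem~\ref{thm1} still hold, so the lowest eigenvalue in the sector is simple for all $\theta$. For $t=0$ it is also simple, with eigenvector $\Phi$, because each internal state fills a whole number of Landau levels. The corresponding spectral projection is therefore continuous in $(\theta,t)$, and the line bundles at $t=0$ and $t=1$ are isomorphic. The bundle at $t=0$ is the tensor product of $\nu$ bundles of filled Landau levels. Its Chern number is $\nu$.

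Finally, the current operators commute with $SU(\kappa)$. In particular they preserve the sector, so the first fact above applies to the highest weight ground state. By Schur's lemma, the Kubo formula takes the same value in all ground states.
\end{proof}

\begin{thebibliography}{99}
\small
\setlength{\itemsep}{0pt}

\bibitem{AU} T.~Ando, Y.~Uemura, Theory of oscillatory $g$ factor in an MOS inversion layer under strong magnetic fields, J. Phys. Soc. Jpn. 37 (1974), 1044.

\bibitem{AS} J.~E. Avron, R.~Seiler, Quantization of the Hall conductance for general, multiparticle Schr\"odinger Hamiltonians, Phys. Rev. Lett. 54 (1985), 259.

\bibitem{BBDF} S.~Bachmann, A.~Bols, W.~De~Roeck, M.~Fraas, Quantization of conductance in gapped interacting systems, Ann. Henri Poincar\'e 19 (2018), 695.

\bibitem{BD} S.~Bachmann, G.~De~Nittis, Lieb--Robinson bounds in the continuum via localized frames, arXiv:2406.15670.

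\bibitem{BHM} S.~Bravyi, M.~B. Hastings, S.~Michalakis, Topological quantum order: stability under local perturbations, J. Math. Phys. 51 (2010), 093512.

\bibitem{BIE} Yu.~A. Bychkov, S.~V. Iordanskii, G.~M. Eliashberg, Two-dimensional electrons in a strong magnetic field, JETP Lett. 33 (1981), 143.

\bibitem{CGMT} H.~D. Cornean, E.~L. Giacomelli, D.~Monaco, M.~H. Thorn, Universality of the Hall conductivity for a weakly interacting magnetic fermionic gas in the Hartree--Fock approximation, arXiv:2602.15522.

\bibitem{CHP} H.~D. Cornean, B.~Helffer, R.~Purice, A Beals criterion for magnetic pseudo-differential operators proved with magnetic Gabor frames, Comm. Partial Differential Equations 43 (2018), 1196.

\bibitem{DFFR} N.~Datta, R.~Fern\'andez, J.~Fr\"ohlich, L.~Rey-Bellet, Low-temperature phase diagrams of quantum lattice systems. II, Helv. Phys. Acta 69 (1996), 752.

\bibitem{DK} N.~Datta, T.~Kennedy, Expansions for one quasiparticle states in spin 1/2 systems, J. Stat. Phys. 108 (2002), 373.

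\bibitem{DS} W.~De~Roeck, M.~Salmhofer, Persistence of exponential decay and spectral gaps for interacting fermions, Commun. Math. Phys. 365 (2019), 773.

\bibitem{GMacP} S.~M. Girvin, A.~H. MacDonald, P.~M. Platzman, Magneto-roton theory of collective excitations in the fractional quantum Hall effect, Phys. Rev. B 33 (1986), 2481.

\bibitem{GMP} A.~Giuliani, V.~Mastropietro, M.~Porta, Universality of the Hall conductivity in interacting electron systems, Commun. Math. Phys. 349 (2017), 1107.

\bibitem{Hastings} M.~B. Hastings, The stability of free Fermi Hamiltonians, J. Math. Phys. 60 (2019), 042201.

\bibitem{HM} M.~B. Hastings, S.~Michalakis, Quantization of Hall conductance for interacting electrons on a torus, Commun. Math. Phys. 334 (2015), 433.

\bibitem{Howe} R.~Howe, Perspectives on invariant theory: Schur duality, multiplicity-free actions and beyond, in: The Schur Lectures (1992), Israel Math. Conf. Proc. 8 (1995), 1.

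\bibitem{KH} C.~Kallin, B.~I. Halperin, Excitations from a filled Landau level in the two-dimensional electron gas, Phys. Rev. B 30 (1984), 5655.

\bibitem{KMTT} H.~Katsura, I.~Maruyama, A.~Tanaka, H.~Tasaki, Ferromagnetism in the Hubbard model with topological/non-topological flat bands, EPL 91 (2010), 57007.

\bibitem{KT} J.~R. Kirkwood, L.~E. Thomas, Expansions and phase transitions for the ground state of quantum Ising lattice systems, Commun. Math. Phys. 88 (1983), 569.

\bibitem{LLS} M.~Lemm, H.~Lu, H.~P. Singh, Lieb--Robinson bound for one-dimensional continuum fermions, arXiv:2611.11655.

\bibitem{MMMTW} G.~Marcelli, T.~Miyao, D.~Monaco, S.~Teufel, M.~Wesle, The colored Hofstadter butterfly as a many-body quantum Hall phase diagram, arXiv:2606.26256.

\bibitem{Mielke} A.~Mielke, Ferromagnetic ground states for the Hubbard model on line graphs, J. Phys. A 24 (1991), L73.

\bibitem{NTW} Q.~Niu, D.~J. Thouless, Y.-S. Wu, Quantized Hall conductance as a topological invariant, Phys. Rev. B 31 (1985), 3372.

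\bibitem{Paldus} J.~Paldus, Group theoretical approach to the configuration interaction and perturbation theory calculations for atomic and molecular systems, J. Chem. Phys. 61 (1974), 5321.

\bibitem{SKKR} S.~L. Sondhi, A.~Karlhede, S.~A. Kivelson, E.~H. Rezayi, Skyrmions and the crossover from the integer to fractional quantum Hall effect at small Zeeman energies, Phys. Rev. B 47 (1993), 16419.

\bibitem{Streda} P.~St\v reda, Theory of quantised Hall conductivity in two dimensions, J. Phys. C 15 (1982), L717.

\bibitem{SRML} K.~D. Stubbs, M.~Ragone, A.~H. MacDonald, L.~Lin, The many-body ground state manifold of flat band interacting Hamiltonian for magic angle twisted bilayer graphene, arXiv:2503.20060.

\bibitem{Tasaki92} H.~Tasaki, Ferromagnetism in the Hubbard models with degenerate single-electron ground states, Phys. Rev. Lett. 69 (1992), 1608.

\bibitem{Tasaki96} H.~Tasaki, Stability of ferromagnetism in Hubbard models with nearly flat bands, J. Stat. Phys. 84 (1996), 535.

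\bibitem{Tasaki03} H.~Tasaki, Ferromagnetism in the Hubbard model: a constructive approach, Commun. Math. Phys. 242 (2003), 445.

\end{thebibliography}

\end{document}
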